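\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{const}[thm]{Construction}
\newtheorem{exmp}[thm]{Example}
\newtheorem{quest}[thm]{Question}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\Sbb}{\mathbb{S}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\KU}{\mathrm{KU}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\gl}{\mathrm{gl}_1}
\newcommand{\br}{\mathrm{br}}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\BW}{BW}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
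\DeclareMathOperator{\map}{map}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Der}{Der}

\title{Brauer groups of Lubin--Tate spectra at the prime $2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We compute the Brauer group of $K(n)$-local modules over a Lubin--Tate spectrum at the prime $2$, as a complete filtered group with explicit quotients. This is the case left open by Hopkins and Lurie. We deduce that for $n\ge 2$ every Azumaya algebra in $K(n)$-local spectra is split by a Lubin--Tate spectrum. For $2$-adic $K$-theory we also solve all extension problems, and find $\Br(\KU_2)\cong\Z_2\oplus\Z/8\oplus\Z/2$.
\end{abstract}
\maketitle

\section{Introduction}

The Brauer group of a complete local ring $R$ can be read off from its residue field. Each map $R/\m^{t+1}\to R/\m^t$ is a square-zero extension, Azumaya algebras lift uniquely along such maps, and in the limit one obtains $\Br(R)\cong\Br(R/\m)$.

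For ring spectra, both this argument and its conclusion fail. Let $E$ be the Lubin--Tate spectrum of a formal group of height $n\geq1$ over a perfect field $k$ of characteristic $p$. Let $\m\subset\pi_0E$ be the maximal ideal, and let $\Br(E)$ be the Brauer group of $K(n)$-local $E$-modules. The residue field $K=E/\m$ is not commutative, so it has no Brauer group. It can instead be an \emph{element} of $\Br(E)$, as Baker--Lazarev \cite{BL04} showed for $\KU/2$ and Angeltveit \cite{Ang} showed at all heights.

Hopkins and Lurie \cite{HL} computed $\Br(E)$ when $p$ is odd. It is the product of the Brauer--Wall group $\BW(k)$ and a complete filtered group with quotients $\m^t/\m^{t+1}$ for $t\ge2$. At odd primes $K$ has a homotopy commutative multiplication. At $p=2$ it has none, and to our knowledge the computation has remained open. The goal of this paper is to carry it out. From now on $p=2$.

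Our approach resembles the treatment of Picard groups by Levy--Li--Zhang \cite{LLZ}. They approach a ring $R$ from a quotient $S=R/I$ through the \emph{descent tower}, which needs no commutativity of $S$. Each step is a pullback, and the fiber on modules is controlled by $\pi_{-1}$ of a layer $I^{\otimes t}\otimes S$. We work one categorical level higher, with the descent tower of $E\to K$, refiltered using the synthetic modules of \cite{HL}. Then $\pi_{-1}$ of a layer controls automorphisms of an Azumaya algebra, $\pi_{-2}$ controls its lifts, and $\pi_{-3}$ contains the obstruction to lifting. The odd groups vanish, which gives:

\begin{thm}[\ref{thm:filtration}]
There is a complete filtration $\Br(E)\supset F^3\supset F^4\supset\cdots$ with $F^t/F^{t'}\cong\m^t/\m^{t'}$ whenever $3\le t<t'\le 2t-2$.
\end{thm}

For $t'=t+1$ our proof follows the strategy of \cite{HL}. We need the wider range to solve extension problems.

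The prime $2$ makes a difference in the quotient $\Br(E)/F^3$. The noncommutativity of $K$ is measured by a nonzero linear form $d$ on $\m/\m^2$ (Lemma \ref{lem:d}). Extend it to a derivation $\partial$ of the polynomial ring $\bigoplus_t\m^t/\m^{t+1}$, and put
\begin{equation}\label{eq:Q}
Q(E)=\{(\ell,q)\in\m/\m^2\times\m^2/\m^3 \mid \partial q=(1+\partial\ell)\,\ell\}.
\end{equation}
This is a group under the addition law of Witt vectors of length two,
\[(\ell,q)+(\ell',q')=(\ell+\ell',\,q+q'+\ell\ell').\]

\begin{thm}[\ref{thm:bottom}]
There are short exact sequences
\begin{gather*}
0\longrightarrow\BW(k)\longrightarrow\Br(E)/F^3\longrightarrow Q(E)\longrightarrow0,\\
0\longrightarrow(\m^2/\m^3,\boxplus)\longrightarrow Q(E)\longrightarrow\Z/2\longrightarrow0,
\end{gather*}
where $q\boxplus q'=q+q'+\partial q\,\partial q'$. The second sequence does not split.
\end{thm}

Thus the odd-primary answer changes in two ways: there is an additional $\Z/2$, and the group law on $\m^2/\m^3$ is deformed.

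Mor \cite{Mor1,Mor2} studied the subgroup of $\Br(\Sp_{K(n)})$ split by Lubin--Tate theory, which is accessible by Galois descent. We show that this accounts for the whole group when $n\geq 2$.

\begin{thm}[\ref{thm:sphere}]
For $n\ge2$, every Azumaya algebra in $\Sp_{K(n)}$ is split by the Lubin--Tate spectrum of the Honda formal group over $\F_{4^n}$.
\end{thm}

Like the theorem of Hopkins and Lurie, our general description leaves extension problems. For $2$-adic $K$-theory we solve them, using Thom spectra attached to integral lattices.

\begin{thm}[\ref{thm:KU}, \ref{cor:finite}]
There is an isomorphism
\[\Br(\KU_2)\cong\Z_2\oplus\Z/8\oplus\Z/2,\]
in which $\Z/2=\BW(\F_2)$ and $\Z/8$ is generated by an $\EE_1$-algebra structure on $\KU/2$. The group $\Br(\Sp_{K(1)})$ is finite.
\end{thm}

\subsection*{Future directions}
The torsion in $\Br(E)/\BW(k)$ is killed by $8$ (Corollary \ref{cor:F4}), and this bound is attained at height $1$. We do not know any torsion at larger heights.

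\begin{quest}
Is $\Br(E)/\BW(k)$ torsion-free for $n\ge2$?
\end{quest}

The lower bound on the order of $\KU/2$ comes from the relation $\eta^3=12\nu$ in $\pi_3\Sbb\cong\Z/24$. This suggests looking for a counterpart at the prime $3$.

\begin{quest}
Does $\Br(\KU_3)$ contain an element of order $3$? Which torsion classes of $\Br(\KU_2)$ descend to the $K(1)$-local sphere?
\end{quest}

\subsection*{Notation and Conventions}
Categories are $\infty$-categories, and $\map$ denotes a mapping spectrum.
\begin{enumerate}
\item Tensor products and endomorphisms of $E$-modules are taken over $E$. We fix a unit $u\in\pi_2E$, and use it to regard graded $k[u^{\pm1}]$-modules as $\Z/2$-graded $k$-vector spaces.
\item The dualizable $K(n)$-local $E$-modules are the perfect ones \cite[Proposition 10.11]{Mat}. As in \cite{HL}, an \emph{Azumaya algebra} is a nonzero perfect $\EE_1$-$E$-algebra $A$ for which $A\otimes A^{\op}\to\End(A)$ is an equivalence. It need not generate the unlocalized category $\Mod(E)$. The group $\Br(E)$ is the monoid of Azumaya algebras modulo the algebras $\End(P)$ with $P\neq0$ perfect.
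\item $\BW$ is the Brauer group of $\Z/2$-graded algebras. By \cite{Sma}, $\BW(\pi_0E)\cong\BW(k)$ is an extension of $H^1(k;\Z/2)$ by $\Br(k)$. Graded Azumaya $\pi_*E$-algebras correspond to Azumaya algebras with free homotopy groups \cite{BRS,GL}. This gives a map $\BW(k)\to\Br(E)$.
\end{enumerate}

\section{Tools for studying Brauer groups}

In this section we filter $\Br(E)$ and identify all quotients except the first. We use Morita theory in the following form.

\begin{lem}\label{lem:morita}
Let $\mathcal C$ be a presentably symmetric monoidal stable category, or an abelian symmetric monoidal category with exact tensor product. Let $A$ be a dualizable algebra in $\mathcal C$ such that $A\otimes-$ is conservative and $A\otimes A^{\op}\to\End(A)$ is an equivalence. Then $X\mapsto X\otimes A$ is an equivalence from $\mathcal C$ to the category of $A$-bimodules.
\end{lem}

\begin{proof}
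Bimodules are left $\End(A)$-modules, so the functor has left adjoint $A^\vee\otimes_{\End(A)}-$. The unit is an equivalence because $A\otimes A^\vee\simeq\End(A)$. The counit is then an equivalence by conservativity.
\end{proof}

\subsection{Molecules and Milnor modules}
Choose a regular sequence $x_1,\dots,x_n$ generating $\m$. Each $E/x_i$ admits an $\EE_1$-$E$-algebra structure \cite{Ang}, and we let $K$ be their tensor product. Write $K_*P=\pi_*(K\otimes P)$. By Nakayama's lemma, $K_*$ is conservative on perfect modules.

Following \cite{HL}, a \emph{molecule} is a finite sum of copies of $K$ and $\Sigma K$. Molecules are closed under duals and under tensoring with perfect modules. Maps into a molecule are killed by $2$, so we can ignore signs.

We recall from \cite[\S\S3--4]{Str} that the Bocksteins $\beta_i\colon K\to\Sigma K$ are derivations, and that
\[\Lambda:=\pi_*\End(K)=k[\beta_1,\dots,\beta_n]/(\beta_1^2,\dots,\beta_n^2).\]
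Moreover, any two products on $E/x_i$ differ by a multiple of the product of the two Bocksteins. Hence the product $\mu$ of $K$ satisfies $\mu^{\op}=\mu\circ\prod_i(1+c_i\beta_i\otimes\beta_i)$ for some $c_i\in k$. Let $V\subset\Lambda$ be the span of the $\beta_i$. We identify it with the dual of $\m/\m^2$, with the $\beta_i$ dual to the $x_i$.

\begin{lem}\label{lem:d}
There are a nonzero $d\in V$ and a homotopy associative unital product $\mu'$ on $K$, for which $V$ acts by derivations, such that $\mu'^{\op}=\mu'\circ(1+d\otimes d)$.
\end{lem}

\begin{proof}
Since $k$ is perfect, we can write $c_i=a_i^2$. Put
\[d=\sum_ia_i\beta_i,\qquad \theta=\prod_{i<j}(1+a_ia_j\beta_i\otimes\beta_j),\qquad\mu'=\mu\circ\theta.\]
The $\beta_i$ are commuting derivations of square zero. So $\mu'$ is unital, they remain derivations, and both triple products for $\mu'$ equal $\mu(\mu\otimes1)\theta_{12}\theta_{13}\theta_{23}$. As $\theta^2=1$, we have
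\[\mu'^{\op}=\mu'\circ\prod_{i,j}(1+a_ia_j\beta_i\otimes\beta_j)=\mu'\circ\prod_i(1+a_i\beta_i\otimes d)=\mu'\circ(1+d\otimes d).\]
A homotopy commutative ring spectrum in which $2=0$ is a sum of shifts of $H\F_2$ \cite{Wur}. Since $K$ is nonzero and $K(n)$-local, it follows that $d\ne0$.
\end{proof}

\begin{defn}
The category $\cM$ of \emph{Milnor modules} consists of the finite-dimensional $\Z/2$-graded $\Lambda$-modules. The tensor product is $\otimes_k$, with $V$ acting by the Leibniz rule, and the symmetry is
\[x\otimes y\longmapsto y\otimes x+dy\otimes dx.\]
\end{defn}

The name is from \cite{HL}. For $n=1$, this is a graded version of the tensor category of Venkatesh \cite{Ven}. By Lemma \ref{lem:d}, the K\"unneth isomorphism for $\mu'$ makes $K_*$ a symmetric monoidal functor from the homotopy category of $\Perf(E)$ to $\cM$.

\begin{lem}\label{lem:molecules}
If $P$ is perfect and $M$ is a molecule, then $[P,M]\cong\Hom_\cM(K_*P,K_*M)$. The functor $K_*$ identifies the homotopy category of molecules with the free $\Lambda$-modules in $\cM$.
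\end{lem}

\begin{proof}
The operator $\beta_j$ is nonzero on $K_*(E/x_i)$ exactly when $i=j$, so $K_*K$ is free of rank one. We have $[P,K]_*\cong\Hom_k(K_*P,k)$, and this isomorphism factors through $\Hom_\Lambda(K_*P,K_*K)$. As $\Lambda$ is a Frobenius algebra, all three spaces have the same dimension.
\end{proof}

\subsection{The descent tower}
Let $I$ be the fiber of $E\to K$. The descent tower of $E\to K$ has stages $E/I^{\otimes(s+1)}$ and layers $I^{\otimes s}\otimes K$ \cite[\S2.2]{LLZ}. As a tower of modules it is the $\Tot$ tower of $K^{\otimes(\bullet+1)}$ \cite[Proposition 2.14]{MNN}. Baker and Lazarev \cite{BL01} computed its spectral sequence. It converges to $\pi_*E$ with the $\m$-adic filtration, and
\begin{equation}\label{eq:BL}
E_2^{s,t}=E_\infty^{s,t}=\m^s\pi_{t-s}E/\m^{s+1}\pi_{t-s}E.
\end{equation}

The stages of this tower are not commutative rings. We therefore refilter it by truncating the terms $K^{\otimes(s+1)}$. The new stages are the global sections of commutative algebras in the following category, which is the stable form of the synthetic $E$-modules of \cite{HL}.

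\begin{const}
Give the additive functors $\Perf(E)^{\op}\to\Sp$ the Day convolution product. The functor $P\mapsto yP=\tau_{\ge0}\map(-,P)$ is symmetric monoidal, so duality gives
\begin{equation}\label{eq:day}
(X\otimes yP)(M)\simeq X(M\otimes P^\vee).
\end{equation}
The functors that vanish on molecules therefore form a localizing ideal. The quotient $\cS$ is the category of additive presheaves of spectra on molecules. It is presentably symmetric monoidal. We give it the pointwise $t$-structure, for which the unit $\one=yE$ is connective and connective objects are closed under tensor products.

By \eqref{eq:day}, the functor $-\otimes yP$ on $\cS$ is $t$-exact, and it is conservative if $P\ne0$. For a molecule $M$ we have $\map(\one,X\otimes yM)\simeq X(M^\vee)$. For $m\ge1$, let $R_m$ be the commutative algebra $\tau_{<m}\one$.
\end{const}

\begin{lem}\label{lem:layers}
Let $1\le m<m'$, and let $J$ be the fiber of $R_{m'}\to R_m$. For $j\le0$ there is an isomorphism
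\[\pi_j\map(\one,J)\cong\m^{m-j}\pi_jE/\m^{m'-j}\pi_jE,\]
natural in automorphisms of $E$. In particular, this group vanishes for odd $j$.
\end{lem}

\begin{proof}
Tensoring with $yK$ is conservative, preserves limits, and splits the cosimplicial object $(yK)^{\otimes(\bullet+1)}$. Thus $X\simeq\Tot(X\otimes (yK)^{\otimes(\bullet+1)})$ for all $X\in\cS$, and
\[\map(\one,\tau_{\ge m}\one)\simeq\Tot\tau_{\ge m}K^{\otimes(\bullet+1)}.\]
The spectral sequence of the right side is the part of \eqref{eq:BL} with $t\ge m$. So its $\pi_j$ maps isomorphically onto $\m^{m-j}\pi_jE$. This map is induced by $\tau_{\geq m}\one\to\map(-,E)$, so it does not depend on $K$. Now take the cofiber of $\tau_{\ge m'}\one\to\tau_{\ge m}\one$.
\end{proof}

\subsection{Relative algebra spaces and pullbacks}

\begin{defn}
An \emph{$m$-algebra} is an $\EE_1$-algebra in $\Mod(R_m)$ whose underlying object is $R_m\otimes yM$ for some molecule $M$. It is \emph{Azumaya} if it satisfies the hypotheses of Lemma \ref{lem:morita}. For $m<m'$, the \emph{relative algebra space} of an $m$-algebra $A$ is the fiber over $A$ of the base change map from the space of $m'$-algebras to the space of $m$-algebras. We call its points \emph{lifts} of $A$.
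\end{defn}

This is the analogue for algebras of the relative module space of \cite{LLZ}. For $P$ perfect and $M$ a molecule, the space of $R_m$-module maps $R_m\otimes yP\to R_m\otimes yM$ is the $(m-1)$-truncation of the space of maps $P\to M$. This has three consequences.
\begin{enumerate}
\item The space of $\EE_1$-$E$-algebras whose underlying module is a molecule is the limit of the spaces of $m$-algebras.
\item By Lemma \ref{lem:molecules}, a $1$-algebra is an algebra in $\cM$ that is free over $\Lambda$.
\item Being Azumaya can be tested on the underlying $1$-algebra.
\end{enumerate}

\begin{prop}\label{prop:lifts}
Let $1\le m<m'\le2m$, and put $N=\m^{m+2}\pi_{-2}E/\m^{m'+2}\pi_{-2}E$. The relative algebra space of an Azumaya $m$-algebra $A$ is nonempty, its components are simply connected, and its set of components is an $N$-torsor.

Write the action as $A'\mapsto A'+w$. For Azumaya $m'$-algebras $A'$ and $B'$ we have
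\[(A'+w)\otimes B'\simeq(A'\otimes B')+w\simeq A'\otimes(B'+w).\]
The action is natural in $m'$ and in automorphisms of $E$.
\end{prop}

\begin{proof}
The fiber $J$ of $R_{m'}\to R_m$ has homotopy in degrees $[m,2m-1]$. By \cite[Theorem 7.4.1.26]{HA}, this map is a square-zero extension in a functorial way. That is, $R_{m'}$ is the pullback of a derivation $\delta$ and the zero derivation $\delta_0$, both of them maps $R_m\to R_m\oplus\Sigma J$. The symmetric monoidal functor
\[\Mod(R_{m'})\longrightarrow\Mod(R_m)\times_{\Mod(R_m\oplus\Sigma J)}\Mod(R_m)\]
is fully faithful. It is an equivalence on connective objects. Indeed, all four rings have the same $\pi_0$, so inspection of the lowest homotopy object shows that the right adjoint preserves connectivity and is conservative on bounded below objects.

Since $yM$ is projective, any connective $R_{m'}$-module lifting $R_m\otimes yM$ is equivalent to $R_{m'}\otimes yM$. So lifts of $A$ are the same as algebra equivalences $\delta_0^*A\simeq\delta^*A$ that reduce to the identity of $A$. These are the sections of the square-zero extension $\delta^*A\to A$, whose fiber is $\Sigma J\otimes A$. Here and below, tensor products are over $R_m$.

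Let $\Omega_A$ be the fiber of the product $A\otimes A\to A$, and let $\Der$ be the spectrum of bimodule maps $\Omega_A\to J\otimes A$. The obstruction to a section lies in $\pi_{-2}\Der$. If it vanishes, the lifts form a torsor under the automorphisms of $\delta_0^*A$ that reduce to the identity, which is the group $\Omega^\infty\Sigma\Der$. Lemma \ref{lem:morita} identifies the spectrum of bimodule maps $A\to J\otimes A$ with $\map(\one,J)$, so there is a fiber sequence
\[\map(\one,J)\longrightarrow\map(\one,J\otimes A)\longrightarrow\Der.\]
The middle term is $\tau_{\geq m}\tau_{<m'}M$, where $M$ is the underlying molecule of $A$, and so it is $1$-connective. Hence $\pi_j\Der\cong\pi_{j-1}\map(\one,J)$ for $j\le0$. Lemma \ref{lem:layers} now gives
\[\pi_0\Der=0,\qquad\pi_{-1}\Der\cong N,\qquad\pi_{-2}\Der=0.\]
This proves the first assertion, and the naturality.

A derivation $D\colon\Omega_A\to\Sigma J\otimes A$ corresponds to $w\in N$ exactly when its restriction along $\Sigma^{-1}A\to\Omega_A$ is $w\otimes A$. Let $B$ be the $m$-algebra underlying $B'$. Tensoring the automorphism defined by $D$ with $B$ gives the automorphism defined by
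\[\Omega_{A\otimes B}\longrightarrow\Omega_A\otimes B\xrightarrow{\,D\otimes B\,}\Sigma J\otimes A\otimes B.\]
This restricts to $w\otimes A\otimes B$. The first equivalence follows, and the second is symmetric.
\end{proof}

In particular, every Azumaya $m$-algebra comes from an Azumaya $E$-algebra. Next we show that distinct lifts remain distinct when the identification with $A$ is forgotten.

\begin{lem}\label{lem:free}
In the situation of Proposition \ref{prop:lifts}, if $A'+w$ and $A'$ are equivalent as $m'$-algebras, then $w=0$.
\end{lem}

\begin{proof}
It suffices to lift every automorphism of $A$ to $A'$. Choose an Azumaya $E$-algebra $\widetilde A$ lifting $A'$, and put $B=K_*\widetilde A$. Consider
\[\pi_0\Aut(\widetilde A)\longrightarrow\pi_0\Aut(A)\longrightarrow\Aut_\cM(B).\]
The second map is injective, since the relative algebra spaces between consecutive levels have simply connected components. So it is enough to show that the composite is surjective.

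Let $\phi\in\Aut_\cM(B)$, and let $B_\phi$ be the bimodule $B$ with right action twisted by $\phi$. By Lemma \ref{lem:morita}, $B_\phi\cong U\otimes B$ with $U$ one-dimensional. The odd operators in $V$ kill $U$. So there is a homogeneous unit $z\in B$, killed by $V$, with $xz=z\phi(x)$ for all $x$. By Lemma \ref{lem:molecules}, $z$ comes from a unit in some $\pi_j\widetilde A$. This unit is an equivalence of right modules $\Sigma^j\widetilde A\simeq\widetilde A$. On endomorphism algebras it induces an automorphism of $\widetilde A$ that realizes conjugation by $z$.
\end{proof}

\subsection{The filtration of the Brauer group}
Let $\Br_m$ be the group of Azumaya $m$-algebras modulo those coming from $\End(P)$, with $P$ a nonzero molecule. Tensoring with $\End(K)$ shows that $\Br(E)$ is unchanged if we allow only molecules in its definition. So there are maps $\Br(E)\to\Br_m$, and we let $F^{m+2}$ be the kernel. In the same way, $\Br_1$ is the Brauer group $\Br(\cM)$ of the category of Milnor modules.

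\begin{thm}\label{thm:filtration}
We have $\Br(E)\cong\lim_t\Br(E)/F^t$ and $\Br(E)/F^3\cong\Br(\cM)$. For $3\le t<t'\le2t-2$ there are isomorphisms
\[F^t/F^{t'}\cong\m^t\pi_{-2}E/\m^{t'}\pi_{-2}E,\]
natural in $t'$ and in automorphisms of $E$.
\end{thm}

\begin{proof}
Every Azumaya $m$-algebra lifts, so $\Br(E)/F^{m+2}\cong\Br_m$. Put $m=t-2$ and $m'=t'-2$. Define
\[\iota\colon N\longrightarrow\ker(\Br_{m'}\to\Br_m),\qquad\iota(w)=[A+w]-[A],\]
where $A$ is any Azumaya $m'$-algebra. By Proposition \ref{prop:lifts}, this is independent of $A$, and it is therefore a homomorphism.

If $[B]$ lies in the kernel, then some $B\otimes\End(P)$ and $\End(P')$ are lifts of the same $m$-algebra. They differ by an element of $N$, so $\iota$ is surjective.

If $\iota(w)=0$, then $(A+w)\otimes\End(P)\simeq A\otimes\End(P')$ for some nonzero molecules $P$ and $P'$. After tensoring them with $E\oplus\Sigma E$, both are sums of copies of $K\oplus\Sigma K$. Counting dimensions then gives $P\simeq P'$. Lemma \ref{lem:free}, applied to $A\otimes\End(P)$, shows that $w=0$.

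It remains to prove completeness. A class in every $F^t$ has a representative $A$ that is equivalent to some $\End(P)$ as a $1$-algebra. Given such an equivalence of $m$-algebras, the two $(m+1)$-algebras differ by an element $w$ with $\iota(w)=0$. So $w=0$ and the equivalence lifts. In the limit, $A\simeq\End(P)$.

Finally, take a compatible sequence of classes $\alpha_m\in\Br_m$. Any representative of $\alpha_m$ has a lift representing $\alpha_{m+1}$, because $\iota$ is surjective. The limit of successive lifts maps to the given sequence.
\end{proof}

\section{Computations of Brauer groups}

We first compute $\Br(\cM)$, which completes the description of $\Br(E)$. We then apply the result to the $K(n)$-local sphere and to $2$-adic $K$-theory.

\subsection{The Brauer group of Milnor modules}
An algebra in $\cM$ is a $\Z/2$-graded $k$-algebra $B$ with a $\Lambda$-action in which $V$ acts by derivations. In a tensor product of algebras we have
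\begin{equation}\label{eq:tensor}
(1\otimes x')(x\otimes1)=x\otimes x'+dx\otimes dx'.
\end{equation}
The algebra $\End(P)$ is $\End_k(P)$, with $v\in V$ acting by the commutator with $v\colon P\to P$. The algebra map $\rho\colon B\otimes B^{\op}\to\End(B)$ is given by
\[\rho(a\otimes b)(x)=a(xb+dx\,db).\]
We write $[\xi,x]=\xi x+x\xi$ and
\[\{\xi,x\}=\rho(\xi\otimes1+1\otimes\xi)(x)=[\xi,x]+dx\,d\xi.\]

Away from characteristic $2$, Brauer groups of modules over exterior Hopf algebras are computed by writing the derivations as commutators \cite{CC,HL}. We do the same with the corrected commutator $\{-,-\}$.

\begin{lem}\label{lem:inner}
Let $B$ be an Azumaya algebra in $\cM$.
\begin{enumerate}
\item If $\{\xi,-\}=0$, then $\xi\in k$.
\item For each $v\in V$ there is a unique odd element $\xi_v\in B$ with $v=\{\xi_v,-\}$. It satisfies $w(\xi_v)\in k$ for all $w\in V$, and $\xi_v^2\in k$.
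\end{enumerate}
\end{lem}

\begin{proof}
In (1), injectivity of $\rho$ gives $\xi\otimes1=1\otimes\xi$, so $\xi\in k$. This also gives the uniqueness in (2).

For existence, let $\epsilon$ be an odd symbol killed by $V$. Make the left module $B\oplus B\epsilon$ into a bimodule in $\cM$ by setting $\epsilon x=x\epsilon+v(x)$. It is an extension of $k\epsilon\otimes B$ by $B$. By Lemma \ref{lem:morita}, it has the form $U\otimes B$ for an extension $U$ of $k\epsilon$ by $k$.

So $U$ contains an odd element $z=\epsilon+\xi$. The even part of $U$ is $k$, and hence $w(\xi)=w(z)\in k$ for all $w$. The bimodule structure of $U\otimes B$ gives $xz=zx+dz\,dx$. This says that $v(x)=\{\xi,x\}$.

Finally, $[\xi,-]=v+d(\xi)\,d$ is the action of an element of $V$, so $[\xi^2,-]=[\xi,[\xi,-]]=0$. Also $d(\xi^2)=0$. Thus $\xi^2\in k$ by (1).
\end{proof}

\begin{const}\label{const:invariant}
By uniqueness, $\xi_v$ is linear in $v$. Define
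\[\tau(v,w)=w(\xi_v),\qquad\ell(v)=d(\xi_v),\qquad q(v)=\xi_v^2.\]
Then $\ell$ is a linear form and $q$ is a quadratic form on $V$, so $\ell\in\m/\m^2$ and $q\in\m^2/\m^3$. Since $[\xi_v,-]=v+\ell(v)d$, the polar form of $q$ is
\begin{equation}\label{eq:polar}
[\xi_v,\xi_w]=\tau(w,v)+\ell(v)\ell(w).
\end{equation}
Taking $v=d$ gives $\partial q=(1+\partial\ell)\ell$. Hence $\Phi(B):=(\ell,q)$ lies in the set $Q(E)$ of \eqref{eq:Q}.
\end{const}

One may view $\Phi(B)$ as a quadratic function on $V$ with values in Witt vectors of length two. For $k=\F_2$, these are the $\Z/4$-valued forms of Brown \cite{Bro}.

\begin{exmp}\label{ex:even}
Let $q$ be any quadratic form on $V$, and put $\ell=\partial q$, so that $\ell(d)=0$. Let $B$ be the Clifford algebra of the nondegenerate form $(v,f)\mapsto q(v)+f(v)$ on $V\oplus V^\vee$. It is central simple. Let $v\in V$ act on $B$ as $[v+\ell(v)d,-]$. These derivations commute and square to zero.

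The element $\xi_v=v\in B$ satisfies $d(\xi_v)=\ell(v)$, so $\{\xi_v,-\}$ is the action of $v$. The image of $\rho$ therefore contains the operator $d$. It also contains all left multiplications, and the right multiplication by any $b$, which is $\rho(1\otimes b)+\rho(1\otimes db)\circ d$. So $\rho$ is surjective, hence bijective. Thus $B$ is Azumaya and $\Phi(B)=(\partial q,q)$.
\end{exmp}

\begin{exmp}\label{ex:odd}
Let $\ell$ be a linear form on $V$ with $\ell(d)=1$, and let $a\in k$. Put $B=k[\xi]/(\xi^2-a)$, with $\xi$ odd and $v(\xi)=\ell(v)$. Then $\{\xi,-\}=d$. This operator and left multiplication by $\xi$ generate $\End_k(B)$, so $B$ is Azumaya. We have $\xi_v=\ell(v)\xi$ and $\Phi(B)=(\ell,a\ell^2)$.
\end{exmp}

\begin{thm}\label{thm:bottom}
There are short exact sequences of groups
\begin{gather*}
0\longrightarrow\BW(k)\longrightarrow\Br(E)/F^3\xrightarrow{\ \Phi\ }Q(E)\longrightarrow0,\\
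0\longrightarrow(\m^2/\m^3,\boxplus)\longrightarrow Q(E)\longrightarrow\Z/2\longrightarrow0.
\end{gather*}
The maps in the second are $q\mapsto(\partial q,q)$ and $(\ell,q)\mapsto\partial\ell$, and it does not split.
\end{thm}

\begin{proof}
We begin with the second sequence. For $(\ell,q)$ and $(\ell',q')$ in $Q(E)$, the Leibniz rule gives
\[\partial(q+q'+\ell\ell')=(1+\partial\ell+\partial\ell')(\ell+\ell').\]
So $Q(E)$ is closed under addition. It is a group because $2(\ell,q)=(0,\ell^2)$ and $4(\ell,q)=0$.

Since $\partial^2q=0$, we have $(1+\partial\ell)\partial\ell=0$, so $\partial\ell\in\F_2$. The elements with $\partial\ell=0$ are exactly the pairs $(\partial q,q)$. Elements with $\partial\ell=1$ exist because $d\neq0$, and all of them have order $4$.

We turn to the first sequence, using $\Br(E)/F^3\cong\Br(\cM)$. Let $B$ and $B'$ be Azumaya, and put $\zeta=\xi_v\otimes1+1\otimes\xi'_v$. Then $d\zeta=\ell(v)+\ell'(v)$ is a scalar, so $\{\zeta,-\}$ is a derivation. By \eqref{eq:tensor},
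\[\{\zeta,x\otimes1\}=\bigl(v(x)+\ell(v)dx+\ell'(v)dx+(\ell(v)+\ell'(v))dx\bigr)\otimes1=v(x)\otimes1,\]
and likewise on $1\otimes x'$. So $\zeta$ is the element $\xi_v$ for $B\otimes B'$. By \eqref{eq:tensor} again,
\[\zeta^2=q(v)+q'(v)+\ell(v)\ell'(v).\]
Thus $\Phi$ is additive. For $\End(P)$, the element $\xi_v$ is the operator $v$ itself, so $\Phi(\End(P))=0$. Hence $\Phi$ is a homomorphism on $\Br(\cM)$. It is surjective by Examples \ref{ex:even} and \ref{ex:odd}.

The map $\BW(k)\to\Br(\cM)$ gives a graded central simple algebra $C$ the zero action of $V$. Clearly $\Phi(C)=0$. If $C\otimes\End(P)\cong\End(P')$ in $\cM$, then forgetting the action shows that $C$ is trivial in $\BW(k)$. So this map is injective.

Suppose finally that $\Phi(B)=0$. Then $v=[\xi_v,-]$, and the $\xi_v$ commute and square to zero. Since $d$ is inner, the image of $\rho$ lies in the algebra generated by left and right multiplications. So $B$ is central simple. Let $C$ be the algebra $B$ with the zero action. Let $P$ be the vector space $B$, with $v$ acting as left multiplication by $\xi_v$. Then the usual isomorphism $B\otimes_kC^{\op}\cong\End_k(P)$ is an isomorphism of algebras in $\cM$. Hence $[B]=[C]$.
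\end{proof}

In particular, $\BW(k)$ is a subgroup of $\Br(E)$ that meets $F^3$ trivially. Let $\psi^3$ be the Adams operation on $E$. It acts trivially on $\pi_0E$ and by $3^{-1}$ on $\pi_{-2}E$.

\begin{cor}\label{cor:F4}
The group $F^4$ is torsion-free, and $\psi^3$ fixes none of its nonzero elements. The torsion subgroup of $\Br(E)/\BW(k)$ is killed by $8$.
\end{cor}

\begin{proof}
Let $\alpha\in F^t\smallsetminus F^{t+1}$ with $t\ge4$. Then $t+2\le2t-2$, so $\alpha$ determines $w\in\m^t\pi_{-2}E/\m^{t+2}\pi_{-2}E$, which is nonzero modulo $\m^{t+1}$. Since $\pi_0E$ is regular and $2\notin\m^2$, we have $2w\ne0$. Both $2\alpha$ and $\psi^3\alpha-\alpha$ correspond to unit multiples of $2w$, so both are nonzero. Odd multiples of $\alpha$ are nonzero in $F^t/F^{t+1}$. The last claim follows because $Q(E)$ is killed by $4$ and $F^3/F^4$ by $2$.
\end{proof}

\subsection{Azumaya algebras over the $K(n)$-local sphere}
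In this subsection $E=E(k)$ is associated with the Honda formal group over a perfect field $k\supseteq\F_{2^n}$. The Morava stabilizer group $\Sbb_n$ acts on $E$, and hence on $\Br(E)$, preserving $\BW(k)$ and the filtration.

\begin{thm}\label{thm:sphere}
If $n\ge2$, then $(\Br(E)/\BW(k))^{\Sbb_n}=0$. Consequently every Azumaya algebra in $\Sp_{K(n)}$ is split by $E(\F_{4^n})$, and the classes split by $E(\F_{2^n})$ form a subgroup of index at most $2$ in $\Br(\Sp_{K(n)})$.
\end{thm}

\begin{proof}
Put $T=\m/\m^2$. We first check which of the invariants in Construction \ref{const:invariant} are natural in $E$. The space $V$ consists of the primitive elements of $\Lambda$. It is thus the space of natural odd endomorphisms of molecules that obey the Leibniz rule for tensor products. It pairs with $x\in\m$ through its action on $K_*(E/x)$. Neither description involves a choice.

Restore the $\Z$-grading, so that $V$ has degree $-1$. For a molecular Azumaya algebra $A$, the class $\xi_v\in K_{-1}A$ is the unique one sent to $v$ by the commutator map $A\to\End(A)$. So it does not depend on the product of $K$, and
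\[\tau\in (T\otimes T)\,u^{-1}\]
is natural. By \eqref{eq:polar}, $\tau$ depends only on the class of $A$. If $\tau=0$, then $\ell=0$ and $\xi_v\in\pi_{-1}A$. In that case $q\in(\Sym^2T)\,u^{-1}$ is natural too.

By Theorems \ref{thm:filtration} and \ref{thm:bottom} and Corollary \ref{cor:F4}, it now suffices to show that $\Sbb_n$ has no nonzero invariants in
\[(T\otimes T)\,u^{-1},\qquad(\Sym^2T)\,u^{-1},\qquad(\Sym^3T)\,u^{-1}.\]
Use the standard generators $u$ and $u_0=2,u_1,\dots,u_{n-1}$, with $v_i=u_iu^{2^i-1}$. The subgroup $\F_{2^n}^\times\subset\Sbb_n$ acts on $u$ with weight $1$ and on $u_i$ with weight $1-2^i$, where weights are taken modulo $2^n-1$.

So $u_iu_ju^{-1}$ is invariant only if $2^i+2^j=2^n$, and $u_iu_ju_lu^{-1}$ is invariant only if $2^i+2^j+2^l=2^n+1$. The invariants of this subgroup in the three spaces are therefore spanned by
\[(u_{n-1}\otimes u_{n-1})u^{-1},\qquad u_{n-1}^2u^{-1},\qquad u_0u_{n-1}^2u^{-1}.\]
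Since $u_0$ is fixed, a nonzero $\Sbb_n$-invariant would force the line $ku_{n-1}\subset T$ to be $\Sbb_n$-stable. But in $BP_*BP$ we have
\[\eta_R(v_{n-1})\equiv v_{n-1}+2t_{n-1}\pmod{(4,v_1,\dots,v_{n-2})},\]
and $t_{n-1}$ takes a unit value on some element of $\Sbb_n$. That element sends $u_{n-1}$ to a vector with nonzero $u_0$-coordinate. This proves the first claim.

A class coming from $\Br(\Sp_{K(n)})$ is $\Sbb_n$-invariant. Its image in $\Br(E(\F_{2^n}))$ thus lies in $\BW(\F_{2^n})=H^1(\F_{2^n};\Z/2)\cong\Z/2$. This group dies over the quadratic extension.
\end{proof}

\subsection{Computations at height $1$}
We bound the order of the class of $E/2$ from below. We then construct one algebra structure on $\KU/2$ that attains the bound. For $E=\KU_2$, the first assertion below is due to Baker--Lazarev \cite{BL04}.

\begin{prop}\label{prop:order}
Let $n=1$, and let $A$ be an $\EE_1$-$E$-algebra with underlying module $E/2$. Then $A$ is Azumaya, and $4[A]\ne0$ in $\Br(E)$.
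\end{prop}

\begin{proof}
The algebra $K_*A$ is free of rank one over $k[d]/d^2$. So it has the form of Example \ref{ex:odd}, and $A$ is Azumaya.

Let $\br$ be the Picard spectrum of presentable module categories over $K(n)$-local $E$-modules. Taking module categories gives a homomorphism $\Br(E)\to\pi_0\br$. Let $\alpha$ be the image of $[A]$. The group $\pi_1\br$ is the Picard group of $E$, which is $\{E,\Sigma E\}$ (see \cite[\S2.3]{LLZ}), and $\tau_{\ge2}\br\simeq\Sigma^2\gl E$.

In a Picard spectrum, multiplication by $\eta$ sends an invertible object to its dimension. So $\eta\alpha$ is the invertible module $\mathcal L=L_{K(1)}(A\otimes_{A\otimes A^{\op}}A)$. Morita theory for right $\End(A)$-modules gives $A\simeq\mathcal L\otimes A^\vee$. As $A^\vee\simeq\Sigma^{-1}A$, we get $\mathcal L\simeq\Sigma E$. Hence $\eta^2\alpha=-1\in\pi_0\gl E$.

Let $\bar\eta\colon\Sigma\Sbb/2\to\Sbb$ extend $\eta$. We claim that
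\begin{equation}\label{eq:etabar}
(-1)\circ\bar\eta\colon\Sigma\Sbb/2\longrightarrow\gl\Sbb\longrightarrow\gl E\quad\text{is nonzero.}
\end{equation}
The $J$-homomorphism $\tau_{\ge1}\mathrm{ko}\to\Sigma\gl\Sbb$ is an isomorphism on $\pi_1$ and $\pi_2$, so $\eta\cdot(-1)$ generates $\pi_1\gl\Sbb$. The adjoint map $\mathbb{RP}^2\to\mathrm{GL}_1\Sbb$ is therefore nonzero on $\pi_1$. After translation to the zero component, it is a stable extension of $\eta$. Its composite with $\Sbb\to E$ is the Toda bracket $\langle 2,\eta,1\rangle=v_1\in\pi_2E/2$, which is nonzero. This proves \eqref{eq:etabar}, and so $\alpha\circ\eta^2\bar\eta\neq0$.

Suppose $4\alpha=0$. Then $\alpha$ factors through $\Sbb/4$. Since $\eta^3=12\nu$ vanishes in $\Sbb/4$, the composite
\[\Sigma^3\Sbb/2\xrightarrow{\ \eta^2\bar\eta\ }\Sbb\longrightarrow\Sbb/4\]
factors through the top cell, by an element of the finite group $\pi_4(\Sbb/4)$. This element maps to zero in the torsion-free group $\pi_4\br=\pi_2E$. So $\alpha\circ\eta^2\bar\eta=0$, a contradiction.
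\end{proof}

Now let $E=\KU_2$. Thom spectra over tori are used in \cite{HL} to construct Azumaya algebras. We apply this construction to the graded twistings of $K$-theory that occur as levels of loop groups \cite{FHT}. A \emph{lattice} is a finitely generated free abelian group $L$ with a $\Z$-valued symmetric bilinear form $b$. It is \emph{even} if $b(x,x)$ is always even. We write $\langle a\rangle$ for $\Z$ with $b(1,1)=a$.

\begin{lem}\label{lem:lattice}
Each lattice $L$ determines a perfect $\EE_1$-$E$-algebra $A(L)$, up to equivalence, with the following properties.
\begin{enumerate}
\item $A(L\oplus L')\simeq A(L)\otimes A(L')$ for orthogonal sums.
\item If $L'\subset L$ has odd index, then $A(L')\simeq A(L)$.
\item If $a$ is odd, then $A(\langle a\rangle)\simeq E/2$ as a module.
\item If $L$ is even, then $A(L)$ is a nonzero free module.
\end{enumerate}
\end{lem}

\begin{proof}
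The Atiyah--Bott--Shapiro orientation $\mathrm{MSpin}^c\to\KU$ is an $\EE_\infty$-map \cite{Joa}. By \cite{ABGHR}, it gives a nullhomotopy of the composite
\[\mathrm{bspin}^c\longrightarrow\tau_{\ge1}\mathrm{ko}\xrightarrow{\ J\ }\Sigma\gl E.\]
Let $\mathfrak t$ be the suspension of the cofiber of the first map. We obtain a map $\mathfrak t\to\Sigma^2\gl E$. The only nonzero homotopy groups of $\mathfrak t$ are $\pi_2=\Z/2$, whose generator maps to $-1$, and $\pi_4=\Z$.

By \eqref{eq:etabar}, the $k$-invariant of $\mathfrak t$ is nonzero. So it is the integral Bockstein of $\mathrm{Sq}^2$, the only nonzero possibility. This means that $\mathfrak t$ is the pullback of
\[\Sigma^2H\F_2\xrightarrow{\ \mathrm{Sq}^2\ }\Sigma^4H\F_2\longleftarrow\Sigma^4H\Z.\]
Let $T_L=L\otimes\mathbb R/L$. As $BT_L$ has no odd cohomology,
\[\widetilde{\mathfrak t}^{\,0}(BT_L)\cong\{(f,g)\in H^2(BT_L;\F_2)\times H^4(BT_L;\Z)\mid f^2\equiv g \bmod 2\},\]
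naturally in the group $L$. Take for $g$ the quadratic form $b(x,x)$, and for $f$ the linear form $b(x,x)\bmod2$. Looping the resulting pointed map $BT_L\to\Omega^\infty\Sigma^2\gl E$ gives an $\EE_1$-map $T_L\to B\mathrm{GL}_1E$. We let $A(L)$ be its Thom spectrum.

The class $(f,g)$ is additive for orthogonal sums, and the Thom spectrum functor is symmetric monoidal. This gives (1).

In (2), the map $T_{L'}\to T_L$ is an isomorphism on mod $2$ homology, and the monodromy $\pm1$ acts trivially on $\pi_*K$. By the Atiyah--Hirzebruch spectral sequence, the algebra map $A(L')\to A(L)$ is a $K_*$-isomorphism, hence an equivalence.

In (3), the monodromy around the circle is $-1$, so the Thom spectrum is the cofiber of $1-(-1)=2$.

In (4), we have $f=0$, so the class comes from $H^4(BT_L;\Z)$. This group consists of decomposables, which die under looping. The map $T_L\to B\mathrm{GL}_1E$ is thus null as a map of spaces, and $A(L)\simeq E\otimes\Sigma^\infty_+T_L$ as a module.
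\end{proof}

\begin{thm}\label{thm:KU}
The class $\kappa=[A(\langle1\rangle)]$ has order $8$, and
\[\Br(\KU_2)=F^4\oplus\langle\kappa\rangle\oplus\BW(\F_2)\cong\Z_2\oplus\Z/8\oplus\Z/2.\]
\end{thm}

\begin{proof}
Let $L\subset\langle1\rangle^{\oplus5}$ be the even lattice of vectors with coordinate sum zero. Together with $(1,1,1,1,1)$ it spans a sublattice $L\oplus\langle5\rangle$ of index $5$. Similarly, $(1,2)$ and $(2,-1)$ span a sublattice $\langle5\rangle^{\oplus2}\subset\langle1\rangle^{\oplus2}$ of index $5$. Lemma \ref{lem:lattice} gives
\[A(L)\otimes A(\langle5\rangle)\simeq A(\langle1\rangle)^{\otimes5},\qquad A(\langle5\rangle)^{\otimes2}\simeq A(\langle1\rangle)^{\otimes2}.\]
By Proposition \ref{prop:order}, $A(\langle1\rangle)$ and $A(\langle5\rangle)$ are Azumaya. So is $A(L)$, by the first equivalence, because tensoring with a nonzero perfect module is conservative on perfect modules. Doubling the first relation and using the second, we get $2[A(L)]=8\kappa$. But $A(L)$ is free, so its class lies in $\BW(\F_2)\cong\Z/2$. Hence $8\kappa=0$.

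Base change to the Lubin--Tate spectrum over $\F_4$ kills $\BW(\F_2)$. It does not kill $4\kappa$, by Proposition \ref{prop:order}. So $4\kappa\notin\BW(\F_2)$, and $\kappa$ and $\BW(\F_2)$ generate a subgroup $H\cong\Z/8\oplus\Z/2$.

By Corollary \ref{cor:F4}, $H\cap F^4=0$. By Theorems \ref{thm:filtration} and \ref{thm:bottom}, the index of $F^4$ is
\[|\BW(\F_2)|\cdot|Q(E)|\cdot|F^3/F^4|=2\cdot4\cdot2=16.\]
Therefore $\Br(\KU_2)=F^4\oplus H$.

Finally, for $t\ge4$ we have $F^t/F^{t+1}\cong\Z/2$ and $F^t/F^{t+2}\cong\Z/4$. So doubling takes a generator of each filtration quotient to a generator of the next. By completeness, $F^4\cong\Z_2$.
\end{proof}

\begin{cor}\label{cor:finite}
At the prime $2$, the group $\Br(\Sp_{K(1)})$ is a finite $2$-group.
\end{cor}

\begin{proof}
Let $\alpha\in\Br(\KU_2)$ come from $\Br(\Sp_{K(1)})$. Then $8\alpha$ is a $\psi^3$-invariant element of $F^4$, so it vanishes by Corollary \ref{cor:F4}. The image of $\Br(\Sp_{K(1)})\to\Br(\KU_2)$ thus lies in the torsion subgroup, which has order $16$. The kernel has order $32$, by \cite{Mor2}.
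\end{proof}

\end{document}
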